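# Complete localization of magnons in a diluted two-dimensional antiferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all magnons of a disordered square-lattice Heisenberg antiferromagnet are exponentially localized within linear spin-wave theory. The disorder consists of nonmagnetic ions at any nonzero concentration, optional substitution by other magnetic ions, and an arbitrarily narrow smooth spread of the exchange constants. We derive a logarithmic bound on the conductance without expanding in the disorder, and show that it leads to exponential decay at large distances. With easy-axis anisotropy, the magnon thermal conductivity is exactly zero at every temperature. Without anisotropy, every magnon of nonzero frequency is localized.

***Introduction.*** Interference between multiply scattered waves can stop transport [1]. In two dimensions its first sign is a logarithmic correction to the conductivity, and scaling theory predicts that all states are eventually localized [2].

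Arakawa and Ohe [3] obtained this correction for the magnons of an antiferromagnet:
$$\kappa_{xx}=\kappa_{xx}^{(\rm Born)}\,[1-{\rm const}\times\ln(L/L_{\rm m})],\tag{1}$$
where $L$ is the length scale and $L_{\rm m}$ the mean free path. Their calculation keeps only the mean-field part of the impurity exchange. It is also of first order in the correction, so it ceases to apply before $\kappa_{xx}$ becomes small. Its extensions remain in the weak-localization regime [4]. Diluted antiferromagnets have also been studied by $T$-matrix and numerical methods [5]. None of these works proves that the magnons are localized.

For electrons, rigorous two-dimensional results were long confined to strong disorder or spectral edges [6,7]. A recent OpenAI preprint [8] establishes pure point spectrum at every disorder strength for independent, uniformly distributed site energies; see also Ref. [9]. That theorem does not cover magnons. Their disorder lies in the bonds, their frequency enters with opposite signs on the two sublattices, and dilution makes the lattice itself random.

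In this paper we prove localization throughout the magnon spectrum, keeping the full impurity exchange. From Ref. [8] we take the following ideas: rare resonant cells used as absorbing ports, screening by those ports, the decrease of a Dirichlet energy when a port is closed with a Cauchy variable, and the closing of many ports with a common phase. Two steps are different. Our cells are dead ends, which give the Cauchy law exactly. We also close the ports in an adaptive order and use a three-port interference inequality, which yields a logarithmic bound directly. The main theorem of Ref. [8] is not used. We set $\hbar=k_{\rm B}=1$, write $\mathbb E$ for the disorder average, and let $C,c>0$ denote constants that may change from line to line.

***Model.*** On the square lattice we consider
$$\hat H=2\sum_{\langle i,j\rangle}J_{ij}\,\hat{\mathbf S}_i\cdot\hat{\mathbf S}_j-D\sum_i(\hat S^z_i)^2,\qquad D\ge0.\tag{2}$$
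Sites are occupied independently. A site is nonmagnetic with probability $n_{\rm v}\in(0,1)$. Otherwise it holds one of finitely many species of spin $S$, one of which we call the host.

A bond $e$ with a nonmagnetic end is absent, and matrix elements involving absent bonds or sites are zero. Given the species, the remaining $J_e$ are independent. Each has a density that depends on the two species, is $C^\infty$ on $\mathbb R$, is positive on a bounded open interval, and vanishes elsewhere. These intervals lie at positive distance from zero and may be arbitrarily narrow. The exchange model of Ref. [3] is the limit of two species, zero widths and $n_{\rm v}=0$.

We choose energy units with $2S=1$ and expand about the Néel state. Let $\sigma_i=1$ and $\hat\Psi_i=\hat a_i$ on sublattice $A$, and let $\sigma_i=-1$ and $\hat\Psi_i=\hat b_i^\dagger$ on $B$. Define $(W\psi)_{\langle i,j\rangle}=\psi_i+\psi_j$ and $J={\rm diag}(J_e)$. The spin-wave Hamiltonian is
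$$\hat H=\hat\Psi^\dagger M\hat\Psi,\qquad M=W^TJW+D=Y^TY,\qquad Y=\begin{pmatrix}J^{1/2}W\\ D^{1/2}\end{pmatrix}.\tag{3}$$
The energy amplitude $\hat\Phi=Y\hat\Psi$ lives on bonds and sites, with positions $\mathbf r_\alpha=(x_\alpha,y_\alpha)$. It obeys $i\partial_t\hat\Phi=\mathcal H\hat\Phi$, where $\mathcal H=Y\sigma Y^T$ is real, symmetric, bounded and of finite range. The nonzero eigenvalues $\omega_\nu$ of $\mathcal H$ are the magnon energies, with the sign distinguishing the two branches.

***Situation.*** The energy current is the time derivative of $\hat\Phi^\dagger x\hat\Phi$, namely $\hat J_{\rm E}=\hat\Phi^\dagger j\hat\Phi$ with $j=i[\mathcal H,x]$. For square samples of $N$ sites we define
$$\kappa_{xx}(\eta)=\limsup_{N\to\infty}\frac1{TN}\,\mathbb E\int_0^\infty\! dt\,e^{-\eta t}\int_0^{1/T}\!d\lambda\,\langle\hat J_{\rm E}(-i\lambda)\hat J_{\rm E}(t)\rangle .\tag{4}$$
The dc conductivity is the limit $\eta\to0+$.

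**Theorem.** (a) Let $D\ge0$, and let $F$ be a continuous function that vanishes near zero. There are $C,\xi<\infty$ such that, on the infinite lattice,
$$\mathbb E\,\sup_t\big|[F(\mathcal H)e^{-i\mathcal Ht}]_{\alpha\beta}\big|\le Ce^{-|\mathbf r_\alpha-\mathbf r_\beta|/\xi}.\tag{5}$$
Almost surely, $\mathcal H$ has pure point spectrum, and its eigenspaces of nonzero frequency are spanned by exponentially decaying vectors.

(b) If $D>0$, then for all $T>0$ and $\eta>0$,
$$\kappa_{xx}(\eta)\le C(1+1/T)\,\eta .\tag{6}$$
In particular, the dc thermal conductivity vanishes.

***Linear-response theory.*** We first show that (a) implies (b). Let $n(\omega)=(e^{\omega/T}-1)^{-1}$ for either sign of $\omega$, and let $\omega_{\mu\nu}=\omega_\mu-\omega_\nu$. By Wick's theorem, the finite-sample expression in Eq. (4) equals
$$\frac1{TN}\,\mathbb E\sum_{\mu,\nu}|j_{\mu\nu}|^2\,\omega_\mu\omega_\nu\frac{n(\omega_\nu)-n(\omega_\mu)}{\omega_{\mu\nu}}\,\frac{\eta}{\eta^2+\omega_{\mu\nu}^2}.\tag{7}$$
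The function $n(\omega)+\frac12-T/\omega$ is odd, increasing and bounded by $\frac12$. The thermal factor in Eq. (7) is therefore at most $T+\|\mathcal H\|/2$. Writing $\|\cdot\|_2$ for the Hilbert–Schmidt norm, we also have
$$\sum_{\mu,\nu}\frac{\eta\,|j_{\mu\nu}|^2}{\eta^2+\omega_{\mu\nu}^2}\le\frac{\eta^2}2\int_0^\infty dt\,e^{-\eta t}\,\big\|[x,e^{-i\mathcal Ht}]\big\|_2^2 .$$
The squared norm per site is at most $Ct^2$. At fixed $t$, its average converges to the infinite-volume value, because $\mathcal H$ has finite range.

For $D>0$, all nonzero eigenvalues satisfy $|\omega_\nu|\ge D$. Hence $e^{-i\mathcal Ht}=1+(e^{-i\mathcal Ht}-1)F(\mathcal H)$ for a suitable $F$. Equation (5) then bounds the infinite-volume value uniformly in $t$, which proves Eq. (6).

To prove (a), we fix a real frequency $\omega\ne\pm D$ and work on the bonds. Define
$$h=J^{-1}+W(D-\omega\sigma)^{-1}W^T,\qquad G=h^{-1}.\tag{8}$$
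The relation $\mathcal H(\mathcal H-\omega)^{-1}=Y(M-\omega\sigma)^{-1}Y^T$ and the Woodbury identity give
$$G_{ee'}=\sqrt{J_eJ_{e'}}\,\big[\omega(\omega-\mathcal H)^{-1}\big]_{ee'}.\tag{9}$$
The matrix $h$ is real and symmetric, with random diagonal terms $1/J_e$. Two bonds sharing a site $i$ are coupled by $1/(D-\omega\sigma_i)\neq0$.

A *sample* $\Lambda$ consists of the bonds with both ends in a finite set of sites, and $G^\Lambda$ is the inverse of the corresponding submatrix of $h$. Its *boundary bonds* have an end adjacent to the exterior. Let $\Lambda_L=[-L,L)^2$, with the origin on $A$. Supplement C shows that (a) follows if, for every $\omega\ne\pm D$,
$$\liminf_{L\to\infty}\;L^3\max_{e_0,u}\mathbb E\,|G^{\Lambda_L}_{e_0u}|^{1/6}=0 .\tag{10}$$
Here $e_0$ runs over the four bonds at the origin and $u$ over the boundary bonds.

We use two known estimates, both for $0<s<1$. First, averaging over $J_e$ and $J_{e'}$ alone gives
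$$\mathbb E|G_{ee'}|^s\le C_s,\tag{11}$$
uniformly in the sample and in any added matrix with nonpositive imaginary part [6,10]. Second, for any contraction $B$ and any matrices $V_1,V_2$,
$$\int_0^{2\pi}\frac{d\theta}{2\pi}\,\|V_1(1-e^{i\theta}B)^{-1}V_2\|_2^s\le C_s\|V_1\|_2^s\|V_2\|_2^s,\tag{12}$$
with $C_s$ independent of the dimension. This is the disk form, proved in Sec. 3 of Ref. [8], of Lemma 3.1 of Ref. [10].

***Scattering theory.*** Nonmagnetic ions can enclose a cluster that is attached to the rest of the crystal by one bond. We use such dead ends as ports.

**Lemma 1.** Either Eq. (10) holds, or the lattice can be tiled by blocks of even side $L_0$, marked independently with probability $p>0$, with the following properties.

- The two outer layers of a marked block are host sites, and its interior is attached to them by a single bond $a$.
- Eliminating the interior replaces $h_{aa}$ by a standard Cauchy variable $v_a$, independent of all remaining variables.
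- Given the marks and species, the remaining $J_e$ have an absolutely continuous law. Bonds touching the perimeter of a block keep their original independent laws.

The proof is in Supplement A. From now on we assume the second alternative, eliminate the interiors, and take samples to be unions of blocks.

We call the bonds $a$ *ports*. A port is *closed* when its diagonal entry is $v_a$. It is *open* when that entry is replaced by $\zeta_a$ with $\gamma_a=-{\rm Im}\,\zeta_a>0$; initially $\zeta_a=-i$. We also attach permanent *absorbers* to prescribed bonds by subtracting $i$ from their diagonal entries, and count them as open ports.

All these matrices are almost surely invertible. Indeed, a null vector vanishes at the open ports, so it is also a null vector of the physical matrix, whose determinant is a nonzero polynomial in the $1/J_e$. By the Ward identity ${\rm Im}\,G=G^\dagger\gamma G$, the scattering matrix of the open ports,
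$$U_{ab}=\delta_{ab}+2i\sqrt{\gamma_a\gamma_b}\,G_{ab},\tag{13}$$
is symmetric and unitary.

**Lemma 2.** If all ports of $\Lambda$ are open with $\zeta=-i$, then $\mathbb E|U_{ab}|^2\le Ce^{-c|\mathbf r_a-\mathbf r_b|}$. If this holds only in a square ring of width $w$ separating $a$ from $b$, then $\mathbb E|U_{ab}|^2\le C|\Lambda|e^{-cw}$.

The proof is in Supplement B.

Planar Brownian motion started at $-i$ hits the real axis with the standard Cauchy law. We can therefore generate the $v_a$ by letting each $\zeta_a$ follow its own Brownian path. A *move* advances one path up to a stopping time. The final values do not depend on the order of the moves, so we may choose that order adaptively.

Consider a move of port $a$, and put $w_a=1-|U_{aa}|^2$. If $w_a=0$, the port is decoupled and can be closed without effect. Otherwise a Schur complement gives
$$G_{aa}=(\zeta_a-\Sigma)^{-1},\qquad G_{ka}=\varphi_kG_{aa},\qquad G_{kl}=G^0_{kl}+\varphi_k\varphi_lG_{aa},$$
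where $\Sigma,\varphi,G^0$ do not depend on $\zeta_a$. The Ward identity gives ${\rm Im}\,\Sigma=\sum_{k\ne a}\gamma_k|\varphi_k|^2$. Introduce the unit vector $u_k=\sqrt{\gamma_k/{\rm Im}\Sigma}\,\varphi_k$ and the conformal coordinate $z=(\zeta_a-\bar\Sigma)/(\zeta_a-\Sigma)$ in the unit disk. For $k,l\neq a$,
$$U_{kl}=A_{kl}+z\,u_ku_l,\qquad |U_{ka}|^2=w_a|u_k|^2,\qquad w_a=1-|z|^2,\tag{14}$$
where $A$ is a contraction independent of $z$.

For a real scalar or vector function $f$ on the ports, define
$$m_a(f)=\sum_b|U_{ab}|^2|f_b-f_a|^2,\qquad I_a(f)=\sum_b|U_{ab}|^2(f_b-f_a),\qquad Q(f)=\tfrac12\sum_am_a(f).$$
We abbreviate $m_a=m_a(\mathbf r)$ and $Q_p=\frac12\sum_{a,b}|U_{ab}|^2|\mathbf r_a-\mathbf r_b|^p$.

Primes denote values after a move, and $\mathbb E'$ is the average over it. By conformal invariance, $\mathbb E'z'=z$. Put $\Delta=\mathbb E'|z'-z|^2$, and say that the move has *size* $\delta$ if $|z'-z|\le\delta w_a$. Then
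$$\mathbb E'Q'(f)=Q(f)-\frac{\Delta\,|I_a(f)|^2}{w_a^2},\qquad |Q'(f)-Q(f)|\le4\delta\,m_a(f),\qquad \mathbb E'Q_3'\le Q_3+3\delta^2m_a^{3/2}.\tag{15}$$

To derive these, take $f$ scalar with $f_a=0$ and regard it as a diagonal matrix. Equation (14) gives
$$Q(f)={\rm tr}(f^2-fUfU^\dagger)={\rm const}-2\,{\rm Re}\,(z\,u^TfA^\dagger fu)-|z|^2(u^\dagger fu)^2 .$$
Both coefficients are bounded by $\|fu\|^2=m_a(f)/w_a$, and $u^\dagger fu=I_a(f)/w_a$. This proves the first two relations; vector functions are treated componentwise.

For the third, note that $|U_{kl}|^2$ increases on average by $\Delta|u_ku_l|^2$, while $|U_{ka}|^2$ decreases by $\Delta|u_k|^2$. Now use $|\mathbf r_k-\mathbf r_l|^3\le(|\mathbf r_k-\mathbf r_a|+|\mathbf r_l-\mathbf r_a|)^3$. The mean increase of $Q_3$ is at most $3\Delta(m_a/w_a)^{3/2}$, as required.

Thus every $Q(f)$ is a nonnegative supermartingale. This is the monotonicity found in Ref. [8].

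We need two kinds of moves.

- A *closing attempt* runs until $|z'|=1$ or $|z'-z|=2w_a$. It has size 2. Since $1-|z|\le w_a$, it closes the port with probability at least $1/3$.
- A *circle move* runs until $|z'-z|=\delta w_a$, with $\delta\le1/4$. It leaves the port open and lowers $Q(f)$ by $\delta^2|I_a(f)|^2$ on average.

For scalar $f$, let $X=UfU^\dagger-f$. Then $X$ is Hermitian, $X_{aa}=I_a(f)$, and $\sum_b|X_{ab}|^2=m_a(f)$. A circle move of $a$ gives, for $k,l\ne a$,
$$\begin{aligned}U'_{kl}&=U_{kl}+\tau\,U_{ka}U_{al},\\ X'_{kl}&=X_{kl}+\tau\,U_{ka}X_{al}+\bar\tau\,X_{ka}\bar U_{la}+\delta^2U_{ka}X_{aa}\bar U_{la},\end{aligned}\tag{16}$$
where $\tau=\delta e^{i\theta}$ with $\theta$ uniform.

**Lemma 3.** Let $a\neq b$ and $c$ be open ports other than absorbers. At most three circle moves on these ports lower $Q(f)$ on average by at least
$$\delta^6\,|U_{ab}X_{bc}U_{ca}|^2.\tag{17}$$
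Before each of these moves, $\max(m_a,m_b,m_c)$ is at most 16 times its initial value.

*Proof.* Suppose the ports are distinct, and move $c$, then $b$, then $a$. After the first move, the coefficient of $e^{-i\theta}$ in $U'_{ab}X'_{ba}$ is exactly $\delta U_{ab}X_{bc}\bar U_{ac}$. Parseval's identity gives
$$\mathbb E'|U'_{ab}X'_{ba}|^2\ge\delta^2|U_{ab}X_{bc}U_{ca}|^2 .$$
In the second move, the coefficient of $e^{i\theta}$ in $X'_{aa}$ is $\delta U_{ab}X_{ba}$, so $\mathbb E'|X'_{aa}|^2\ge\delta^2|U_{ab}X_{ba}|^2$. The third move lowers $Q(f)$ by $\delta^2|X_{aa}|^2$, and no move raises its mean. If $c=a$, omit the first move. If $c=b$, move only $b$.

Finally, a circle move of a port $l$ multiplies $w_l$ by at most $3/2$. By Eq. (16),
$$\sqrt{m'_k}\le\sqrt{3m_k/2}+\delta(\sqrt{m_k}+\sqrt{m_l}).$$
The maximum therefore grows by less than a factor 4 per move. ∎

***Logarithmic suppression in two dimensions.*** Take the ring $\Lambda_{8L}\setminus\Lambda_L$, with $L$ a multiple of $2L_0$ and absorbers on its boundary bonds. The open ports inside $\Lambda_{2L}$ form one contact, and those outside $\Lambda_{4L}$ form the other. We call the ports in between *movable*. Let $g_L$ be the total transmission between the contacts when all movable ports are closed.

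**Proposition.** There is $g_0<\infty$ such that $\mathbb Eg_L\le g_0$. Moreover, for every $\epsilon\in(0,1)$ there are $c_\epsilon>0$ and $L_\epsilon$ such that, for $L\ge L_\epsilon$,
$$\mathbb Eg_L\le g_0-c_\epsilon\,[\,\mathbb E\min(g_L,1)-5\epsilon\,]\,\ln(L/L_\epsilon).\tag{18}$$

*Proof.* Measure positions in units of $L$. Let $f=0$ for $|\mathbf r|_\infty\le5/2$ and $f=1$ for $|\mathbf r|_\infty\ge7/2$, with linear interpolation. Then $f$ is 1-Lipschitz, and the final value of $Q(f)$ is $g_L$. Start with all ports open. By Lemma 2, initially
$$\mathbb EQ(f)\le\mathbb EQ_2\le g_0,\qquad \mathbb EQ_3\le C/L,\qquad \mathbb Em_a^2\le C/L^4 .$$
The first assertion follows from Eq. (15).

*Step 1: the order of the moves.* Round $n$ begins when $n$ movable ports remain open. Put $\ell=n^{-1/2}$. Call a triple of open movable ports *good* if
$$a\ne b,\qquad m_a,m_b,m_c\le K_*\ell^2,\qquad |U_{ab}X_{bc}U_{ca}|\ge\beta\ell .$$
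The constants $K_*\geq1$ and $\beta>0$ will be fixed in Step 3.

If a good triple exists, apply Lemma 3 to one, with $\delta=1/(16K_*)$. Then make closing attempts, each on the open movable port with the smallest $m_a$, until one succeeds.

If $Q_2>g_0/\epsilon$ at the start of a round or before an attempt, abandon this procedure and close all movable ports. By the maximal inequality for supermartingales, this has probability at most $\epsilon$.

*Step 2: jumps stay short and spread out.* In each closing attempt, $m_a\le2Q_2/n$. So for every move in round $n$, the product of its size and $m_a$ is at most $C_1/n$. Here and below, $C_1$ may depend on $\epsilon$ but not on $K_*$ or $\beta$. The expected number of moves per round is at most 6.

Fix $n\le L$. Stop at the start of round $n$ or at abandonment, or at once if there are fewer than $n$ movable ports. Summing the last relation of Eq. (15) over the earlier rounds gives $\mathbb EQ_3\le C_1\ell$.

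Next, tile the plane by squares $\square$ of side $\rho\ell$, where $1\le\rho\le1/\ell$. Choose uniformly Lipschitz vector functions $\phi_\square$ that equal $\mathbf r-\mathbf r_\square$ on the tripled square and vanish outside the fivefold square. Bounded overlap gives $\sum_\square m_a(\phi_\square)\le Cm_a$.

Initially, Minkowski's inequality gives $\mathbb EQ(\phi_\square)^2\le C(\rho\ell)^4$, and there are $O((\rho\ell)^{-2})$ relevant squares. For a nonnegative supermartingale, $\mathbb E'Q'^2\le Q^2+\mathbb E'(Q'-Q)^2$. By Eq. (15), a move in round $n'$ thus raises $\sum_\square Q(\phi_\square)^2$ by at most $C_1/n'^2$ on average. At our stopping time,
$$\mathbb EQ_3\le C_1\ell,\qquad \mathbb E\sum_\square Q(\phi_\square)^2\le C_1\rho^2\ell^2 .\tag{19}$$

Fix $C_1\geq1$ as in Eq. (19), and take $\rho=\rho_1:=4C_1/\epsilon^2$. The number of movable ports is binomial with mean proportional to $L^2$. For large $L$ it exceeds $L$ with probability at least $1-\epsilon$. Markov's inequality now shows that, with probability at least $1-4\epsilon$, round $n$ is played and starts with
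$$Q_2\le g_0/\epsilon,\qquad Q_3\le C_1\ell/\epsilon,\qquad \sum_\square Q(\phi_\square)^2\le C_1\rho_1^2\ell^2/\epsilon .\tag{20}$$

*Step 3: a good triple exists.* Assume Eq. (20), $Q(f)\ge\epsilon$, and $n\ge n_*(\epsilon)$. Jumps longer than $\rho_1\ell$ contribute at most $Q_3/(\rho_1\ell)\le\epsilon/4$ to $Q(f)$. The shorter jumps that start in $\square$ contribute at most $Q(\phi_\square)$.

For $\rho\ge\rho_1$, define the $\rho$-load of a square as $\sum_a(1+nm_a)$, summed over open movable ports within distance $\rho\ell$ of it. The loads add up to at most $C\rho^2(1+2g_0/\epsilon)n$. Hence at most $C\rho^2(1+2g_0/\epsilon)n/K$ squares have load above $K$. By Cauchy–Schwarz and Eq. (20), there is $K(\rho)\geq1$, independent of $n$, such that the squares with $\rho$-load above $K(\rho)$ contribute at most $\epsilon/4$.

Set
$$\beta_1=\sqrt{\epsilon/2K(\rho_1)},\qquad \rho_2=\max\{\rho_1,\,2K(\rho_1)/\beta_1\}.$$
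Discard the long jumps, and those starting in squares overloaded for $\rho_1$ or $\rho_2$. The remaining jumps contribute at least $\epsilon/4$. For large $n_*$, every port within $(\rho_1+\rho_2)\ell$ of the region where $f$ varies is movable. So at most $nK(\rho_1)$ ordered pairs contribute, and one of them satisfies
$$\beta_1\ell\le|U_{ab}(f_a-f_b)|=\Big|\sum_cX_{bc}U_{ca}\Big| .$$
The equality is the identity $XU=[U,f]$.

By Cauchy–Schwarz, the terms with $|\mathbf r_c-\mathbf r_a|>\rho_2\ell$ sum to at most
$$\frac{\sqrt{m_am_b}}{\rho_2\ell}\le\frac{K(\rho_1)\ell}{\rho_2}\le\frac{\beta_1\ell}2 .$$
At most $K(\rho_2)$ terms remain, so one has $|X_{bc}U_{ca}|\ge\beta_1\ell/2K(\rho_2)$. Also $|U_{ab}|\ge\beta_1/\rho_1$. The triple is therefore good with
$$K_*=K(\rho_2),\qquad \beta=\beta_1^2/[2\rho_1K(\rho_2)].$$
These constants do not depend on $\delta$, so the choice in Step 1 is not circular.

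*Step 4: summing the losses.* Let $P_n$ be the probability that round $n$ is played with a good triple. If Eq. (20) holds and there is no good triple, then $Q(f)<\epsilon$, and the conditional mean of $g_L$ is below $\epsilon$. Hence
$$\mathbb E\min(g_L,1)\le5\epsilon+P_n\qquad(n_*\le n\le L).$$
By Lemma 3, round $n$ lowers $\mathbb EQ(f)$ by at least $P_n\delta^6\beta^2/n$. Summing the harmonic series proves Eq. (18). ∎

***Strong localization.*** Since $g_L\ge0$, Eq. (18) forces $g_L\to0$ in probability. Together with $\mathbb Eg_L\le g_0$, this gives $\mathbb Eg_L^{1/4}\to0$. We now deduce Eq. (10).

In the sample $\Lambda_L$, put absorbers on $e_0$ and on the boundary bonds. Close the ports in $\Lambda_{L/2}$ and leave the others open. Let $t_L$ be the total transmission from $e_0$ to the other open ports. We claim that
$$\mathbb Et_{8L}^{1/4}\le C\,\mathbb Eg_L^{1/4}\;\mathbb Et_L^{1/4}+CL^Ce^{-cL}.\tag{21}$$

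In the system defining $t_{8L}$, let $O$ be the open ports other than $e_0$. Open also the set $P$ of ports in $\Lambda_{2L}\setminus\Lambda_{L/2}$. By the Woodbury identity, closing $P$ again changes the row $U_{e_0O}$ to
$$U_{e_0O}+U_{e_0P}\,Z\,(1-U_{PP}Z)^{-1}U_{PO},\qquad Z={\rm diag}\frac{v_a+i}{v_a-i}.$$
The entries of $Z$ are independent uniform phases, so we may average over a common rotation. Equation (12) gives
$$\mathbb Et_{8L}^{1/4}\le\mathbb E\|U_{e_0O}\|_2^{1/2}+C\,\mathbb E\big(\|U_{e_0P}\|_2^{1/2}\|U_{PO}\|_2^{1/2}\big).$$
The first term is exponentially small by Lemma 2.

Now cut the sample along the edge of $\Lambda_L$ and put absorbers on the new boundary bonds. This produces independent copies of the systems defining $t_L$ and $g_L$. In the cut system,
$$\|U_{e_0P}\|_2^2\le t_L,\qquad \|U_{PO}\|_2^2\le g_L.$$
It remains to bound the effect of the cut. We have $G-G^{\rm cut}=-G^{\rm cut}VG$, with $V$ bounded and supported at the cut. The entries of $G^{\rm cut}$ from $e_0$ or $O$ to the cut are exponentially small in mean square, by Lemma 2. For an open port $k$, the other factor obeys $|G_{ek}|^2\le|G_{ee}|$, so Eq. (11) controls it. Hölder's inequality then bounds the error by $CL^Ce^{-cL}$, which proves Eq. (21).

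The coefficient $C\,\mathbb Eg_L^{1/4}$ tends to zero. Along $L=2L_0\cdot8^m$, the quantity $\mathbb Et_L^{1/4}$ therefore decays faster than every power of $L$.

Close the remaining ports, and call the resulting Green's function $G'$. Equation (12) gives $\mathbb E|G'_{e_0u}|^{1/2}\le C\,\mathbb Et_L^{1/4}$ for every boundary bond $u$. Let $G''$ have an absorber only on $e_0$. Two resolvent identities yield
$$|G^{\Lambda_L}_{e_0u}|\le(1+|G^{\Lambda_L}_{e_0e_0}|)\sum_{v\ {\rm boundary}}|G'_{e_0v}|\,(\delta_{vu}+|G''_{vu}|).$$
By Hölder's inequality and Eq. (11),
$$\mathbb E|G^{\Lambda_L}_{e_0u}|^{1/6}\le CL\,(\mathbb Et_L^{1/4})^{1/3}.$$
This proves Eq. (10), and hence the Theorem.

***Discussion.*** The proof uses the two conditions expected from weak-localization theory. The symmetry $U=U^T$ makes the loss in Eq. (15) a square. Two dimensions make $Q_2$ independent of the scale, so that a typical jump spans a bounded number of ports. Each round then removes an amount of order $1/n$, and the logarithm is the sum of these losses.

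The result has definite limits. It concerns noninteracting spin waves, and inelastic scattering is expected to restore some conduction. It requires $n_{\rm v}>0$ and a nonzero spread of the $J_e$, although both may be arbitrarily small. The strictly binary model of Ref. [3] is thus a limit of the models covered, but is not itself covered. We do not compute $\xi$, which may be extremely large, and Eq. (18) does not determine the coefficient in Eq. (1). For $D=0$, the length $\xi$ may diverge as $\omega\to0$, and we make no claim about $\kappa_{xx}$.

Diluted layered magnets such as Rb$_2$Mn$_{1-x}$Mg$_x$F$_4$ and La$_2$Cu$_{1-x}$Zn$_x$O$_4$ are natural realizations, to the extent that interlayer coupling is negligible. The Theorem applies at small $x$, far from the percolation threshold, where the magnetic lattice is well connected.

***Summary.*** We have proved that the spin waves of a diluted square-lattice antiferromagnet with weak exchange randomness are exponentially localized at every nonzero frequency. The logarithmic suppression of the conductance continues until the conductance is small, and then turns into exponential decay. With easy-axis anisotropy, the magnon thermal conductivity vanishes at all temperatures.

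## Supplemental Material

***A. Proof of Lemma 1.*** Call a configuration $\epsilon$-interior if only finitely many sites differ from the host, and every $1/J_e$ is at least $\epsilon$ from the ends of its interval. There are two cases.

*Case I.* For some $\epsilon>0$, an $\epsilon$-interior configuration has a finitely supported vector $\chi$ on its infinite cluster with $\|h\chi\|<\epsilon\|\chi\|$.

Take a large block whose two outer layers are host sites. Make the third layer nonmagnetic except for one site away from the corners, and let $a$ be the bond joining that site to the second layer. Fill the interior with host sites, and insert two distant, sublattice-preserving copies of a square that contains the defects and the support of $\chi$ with a margin.

Let $\mathcal K$ consist of $a$ and the interior bonds connected to it. The two copies of $\chi$ show that the submatrix $h_{\mathcal K}$ has at least two eigenvalues in $(-\epsilon,\epsilon)$.

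For almost all values of the $J_e$, no eigenvector of $h_{\mathcal K}$ vanishes at $a$. To see this, suppose one has support $Z\ne\mathcal K$. The equation at a bond adjacent to $Z$ imposes a nontrivial linear constraint on it. Up to scale, the vector and its eigenvalue then depend on at most $|Z|-1$ parameters. They determine all $|Z|$ values $J_e$ on $Z$, which therefore lie in a null set.

After an arbitrarily small perturbation, the function $s\mapsto[(h_{\mathcal K}-s)^{-1}]_{aa}$ thus has two distinct poles in $(-\epsilon,\epsilon)$. Between consecutive poles it increases through all real values with positive derivative. The shift $s$ is an allowed change of all the $1/J_e$.

Eliminating the interior replaces $h_{aa}$ by $v=1/[h_{\mathcal K}^{-1}]_{aa}$. We have shown that every point of the circle $\mathbb R\cup\{\infty\}$ is attained by $v$ with nonzero derivative, at a point where the density of the $J_e$ is positive. By compactness, the density $q(v)$ is at least $p'/[\pi(1+v^2)]$ for some $p'>0$.

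Whenever a block has this pattern of species, mark it with probability $p'/[\pi(1+v^2)q(v)]$. All the stated properties follow.

*Case II.* Otherwise, for every $\epsilon$ and every $\epsilon$-interior configuration, $h$ has no spectrum in $(-\epsilon,\epsilon)$ on the infinite cluster.

Put $\epsilon=L^{-1/2}$. The densities vanish to infinite order at their endpoints. So, except with probability smaller than any power of $1/L$, the configuration in $\Lambda_L$ extends by host sites to an $\epsilon$-interior one.

If $e_0$ is not connected to the boundary, then $G^{\Lambda_L}_{e_0u}=0$. If it is, then it belongs to the infinite cluster of the extension. The Combes–Thomas estimate [11] bounds the Green's function of the extension, from $e_0$ to the edge of $\Lambda_L$, by $C\epsilon^{-1}e^{-c\epsilon L}$. One resolvent identity and Eq. (11) give Eq. (10). The exceptional event is handled by Eq. (11) and Cauchy–Schwarz. ∎

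***B. Proof of Lemma 2.*** Fix a large $R$ and put $k=\lceil R^{1/4}\rceil$. Let $B_r$ be concentric squares of half-width $r$, with all ports in $B_{4R}$ open. Call a cluster *large* if its diameter exceeds $k$.

*Large clusters pass near ports.* Explore the cluster of a bond by revealing, one at a time, blocks adjacent to its known part. Each new block is marked with probability $p$, and in that case its port belongs to the cluster. Hence, with probability at least $1-CR^2e^{-ck}$, every bond of a large cluster in $B_{3R}$ is joined to a port by a path that stays within distance $k$ of it.

*Ports control solutions.* On this event, let $\chi$ solve the homogeneous equation in $B_{3R}$ and vanish at the ports there. We may take $\chi$ real. Let $Z$ be its support within large clusters, and put $u(r)=|Z\cap B_r|$. Let $N_r$ count the present bonds of $B_r\setminus Z$ that are adjacent to $Z$.

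The equations at these $N_r$ bonds are nontrivial linear constraints on $\chi$ in $Z\cap B_{r+1}$, with coefficients independent of the $J_e$. Each variable occurs in at most six of them, so their rank is at least $N_r/6$. The equations on $Z\cap B_r$ determine the $u(r)$ exchange constants there as smooth functions of $\chi$. Counting dimensions gives, almost surely and whenever $u(r)>0$,
$$u(r+1)-N_r/6\ge u(r).$$
Each path from $Z\cap B_{r-k}$ to a nearby port must leave $Z$, so $N_r\ge ck^{-2}u(r-k)$. Therefore
$$u(r+1)\ge(1+ck^{-2})\,u(r-k).$$
If $u(R)\ge1$, iteration gives $u(3R)\ge e^{cR/k^3}$. For large $R$ this exceeds the number of bonds in $B_{3R}$. Hence $u(R)=0$.

By finite-dimensional linear algebra, every solution in $B_{3R}$ now satisfies
$$\sum_{e\in B_R,\ \text{large clusters}}|\chi_e|^2\le K\sum_{\text{ports}\ b\in B_{3R}}|\chi_b|^2\tag{22}$$
for some finite $K$ depending on the configuration.

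Tile the plane by cells of side $R$, and call a cell *good* if Eq. (22) holds around it with a fixed $K$. There are only finitely many local geometries of the sample and its absorbers. Taking $R$ and then $K$ large therefore makes the probability of a bad cell uniformly as small as we wish. Goodness depends only on the configuration in $B_{4R}$.

*Decay.* Let $\chi$ be the column of $G$ at $a$. Count only good cells whose $B_{4R}$ avoids $a$ and, for the second assertion, lies in the ring. Let $d(e)$ be the least number of bonds in such cells on a path of the full lattice from $a$ to $e$.

The vector $\chi$ is supported on the cluster of $a$, which is large if it reaches these cells. Multiply the equation for $\chi$ by $e^{\mu d}\bar\chi$ and take the imaginary part. The hopping terms survive only where $d$ varies, that is, at good cells. Equation (22) gives
$$\sum_{\text{ports}}e^{\mu d(b)}|\chi_b|^2\le|\chi_a|+C\mu Ke^{C\mu R}\sum_{\text{ports}}e^{\mu d(b)}|\chi_b|^2 .$$
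Since $|\chi_a|\le1$, a small $\mu$ yields $|U_{ab}|^2\le8e^{-\mu d(b)}$.

Finally, a Peierls estimate for the finitely dependent bad cells gives $d(b)\ge c|\mathbf r_a-\mathbf r_b|-C$, except with probability $Ce^{-c|\mathbf r_a-\mathbf r_b|}$. For the ring it gives $d(b)\ge cw-C$, except with probability $C|\Lambda|e^{-cw}$. Both assertions follow. ∎

***C. Equation (10) implies part (a).*** We adapt the arguments of Refs. [12,13]. Put $s=1/6$, and let $\mathcal I$ be a compact set of frequencies avoiding $0$ and $\pm D$.

*Decay of fractional moments.* Let $G$ belong to a large square containing $\Lambda_L$, and let $y$ be a bond beyond $\Lambda_{L+2}$. Let $G^{\rm out}$ belong to the part of the square outside $\Lambda_L$. Two resolvent identities give
$$G_{e_0y}=\sum G^{\Lambda_L}_{e_0u}\,h_{uu'}\,G_{u'v}\,h_{vv'}\,G^{\rm out}_{v'y},$$
where $u'$ and $v$ cross the edge of $\Lambda_L$. The two outer Green's functions are independent of each other and of $J_{u'},J_v$. Equation (11) therefore removes the middle one.

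Next write
$$G^{\rm out}_{v'y}=G_{v'y}+\sum G^{\rm out}_{v'w'}\,h_{w'w}\,G_{wy}.$$
By Cramer's rule, $G_{wy}=p_1/p_2$, with polynomials that are affine in each of $1/J_{v'}$ and $1/J_{w'}$. For a bounded density of compact support and $t<1$, one has $\mathbb E|\alpha+\beta V|^{-t}\le C(|\alpha|+|\beta|)^{-t}$. Applying this in each variable gives $\mathbb E|p_i|^{-t}\le C\|p_i\|^{-t}$, where $\|p_i\|$ is the norm of the coefficients.

Averaging over these two variables only, we obtain
$$(\mathbb E|G_{wy}|^{2s})^{1/2}\le C(\|p_1\|/\|p_2\|)^s\le C\,\mathbb E|G_{wy}|^s.$$
Cauchy–Schwarz and Eq. (11) then remove $G^{\rm out}_{v'w'}$. The result is
$$\mathbb E|G_{e_0y}|^s\le CL^3\,\max_u\mathbb E|G^{\Lambda_L}_{e_0u}|^s\;\max_{w\in\Lambda_{L+2}}\mathbb E|G_{wy}|^s .$$

By Eq. (10), the prefactor is below $1/2$ for some $L$. It is continuous in $\omega$, because Eq. (11) gives uniform integrability. Finitely many values of $L$ therefore cover $\mathcal I$. Every bond has an end on $A$, so we may translate and iterate. For all sufficiently large squares,
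$$\sup_{\omega\in\mathcal I}\mathbb E|G_{ee'}|^s\le Ce^{-c|\mathbf r_e-\mathbf r_{e'}|}.\tag{23}$$

*Eigenvectors.* Let $\Pi_\nu$ be the spectral projections of $\mathcal H$ in the square. We have $1/G_{ee}=1/J_e-d(\omega)$, where both $d$ and $G_{ee'}/G_{ee}$ are rational functions independent of $J_e$. Compare residues in Eq. (9) at an eigenvalue with $\Pi_\nu(e,e)\ne0$:
$$d(\omega_\nu)=\frac1{J_e},\qquad \Pi_\nu(e,e)=\frac1{J_e|\omega_\nu d'(\omega_\nu)|},\qquad \Big|\frac{\Pi_\nu(e,e')}{\Pi_\nu(e,e)}\Big|\le C\Big|\frac{G_{ee'}}{G_{ee}}(\omega_\nu)\Big| .$$
Change the integration variable from $1/J_e$ to $\omega$. Whenever $d(\omega)$ lies in the support of $1/J_e$, the factor $1/G_{ee}$ is bounded. Hence
$$\mathbb E\sum_{\omega_\nu\in\mathcal I}\Pi_\nu(e,e)^{1-s}|\Pi_\nu(e,e')|^s\le C\int_{\mathcal I}d\omega\,\mathbb E|G_{ee'}|^s .$$
Since $|\Pi_\nu(e,e')|^2\le\Pi_\nu(e,e)\Pi_\nu(e',e')$, Eq. (23) gives exponential decay of $\mathbb E\sum_{\omega_\nu\in\mathcal I}|\Pi_\nu(e,e')|$.

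The site components of an eigenvector $\phi$ are
$$\phi_i=D^{1/2}(\omega\sigma_i-D)^{-1}\sum_{e\ni i}J_e^{1/2}\phi_e,$$
so they obey the same bound.

It remains to treat frequencies near $\pm D$ when $D>0$. Isolated spins contribute only diagonal terms. On any other cluster, for $0\le\omega\le D$,
$$\psi^T(M-\omega\sigma)\psi\ge\tfrac14\sum_{\langle i,j\rangle,\;j\in B}\big[J_{ij}(\psi_i+\psi_j)^2+D\psi_j^2\big]\ge c\|\psi\|^2,$$
and similarly for $-D\le\omega\le0$. Such clusters therefore have no magnon with $|\omega_\nu|<D+c$. Thus a single set $\mathcal I$ suffices for each $F$. Letting the square grow and using Fatou's lemma proves Eq. (5).

By Eq. (5), the orbits of the vectors $F(\mathcal H)\delta_\alpha$ are almost surely precompact. The RAGE theorem [14] then excludes continuous spectrum. Averaging these orbits against $e^{i\omega t}$ gives exponentially decaying vectors that span each eigenspace with $\omega\ne0$. ∎

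## References

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] E. Abrahams, P. W. Anderson, D. C. Licciardello, and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

[3] N. Arakawa and J. Ohe, arXiv:1710.03445.

[4] N. Arakawa and J. Ohe, arXiv:1710.03446; arXiv:1712.05575.

[5] A. L. Chernyshev, Y. C. Chen, and A. H. Castro Neto, arXiv:cond-mat/0107488; E. R. Mucciolo, A. H. Castro Neto, and C. Chamon, arXiv:cond-mat/0402102.

[6] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

[7] J. Ding and C. K. Smart, Invent. Math. **219**, 467 (2020); L. Li, S. Liu, and L. Zhang, arXiv:2609.30209.

[8] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint dated 23 September 2026, github.com/openai/math.

[9] F. Yang and J. Yin, arXiv:2612.36895, Sec. 1.

[10] M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker, and G. Stolz, Invent. Math. **163**, 343 (2006).

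[11] J. M. Combes and L. Thomas, Commun. Math. Phys. **34**, 251 (1973).

[12] M. Aizenman, J. H. Schenker, R. M. Friedrich, and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001).

[13] M. Aizenman, Rev. Math. Phys. **6**, 1163 (1994).

[14] M. Aizenman and S. Warzel, *Random Operators* (American Mathematical Society, Providence, 2015).
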